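\documentclass[12pt, a4paper]{amsart}
\usepackage[hmargin=32mm, vmargin=27mm, includefoot, twoside]{geometry}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\usepackage{mathrsfs}
\usepackage{lmodern}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarkintro}{Remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbf{F}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\SSS}{\mathscr{S}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\inv}{^{-1}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\DeclareMathOperator{\height}{ht}

\begin{document}

\renewcommand{\proofname}{{\bf Proof}}

\title[Abstract normal subgroups of simple groups]{Abstract normal subgroups of simple locally compact groups}
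\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-discrete, compactly generated, topologically simple, totally disconnected locally compact group has a smallest nontrivial abstract normal subgroup. This subgroup is abstractly simple and contains an infinite compact commensurated subgroup. It is the whole group as soon as the group acts properly and chamber-transitively on a locally finite building, or properly and cocompactly on a tree, or more generally is compactly presented and has no non-split central extension by $\QQ$. The key point is that all elements of a suitable compact subgroup are products of a bounded number of commutators with prescribed elements. The same method shows that Mathieu--Rousseau completions of Kac--Moody groups of indefinite type are simple, modulo the kernel of their action on the building, over every field.
\end{abstract}

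\maketitle

\section{Introduction}
A nontrivial topological group is {\bf topologically simple} if it has no proper nontrivial closed normal subgroup, and {\bf abstractly simple} if it has no proper nontrivial normal subgroup at all. Let $\SSS$ denote the class of non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups. Its members include simple algebraic groups over local fields, many automorphism groups of trees, and the simple quotients of complete Kac--Moody groups over finite fields. They are basic building blocks in the structure theory of locally compact groups (\cite{CM}).

Topological simplicity can often be obtained from general principles. For instance, an irreducible BN-pair with compact open Borel subgroup always gives rise to a topologically simple group (\cite[Corollary~3.1]{CM}). It is harder to control the normal subgroups that are not closed. This problem was raised by J.~Tits for complete Kac--Moody groups (\cite{Tits89}), and for the whole class $\SSS$ by P-E.~Caprace and N.~Monod (\cite[Question~II.10]{CM}; see also \cite[Question~1]{CRW17}).

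Two approaches have been available. The first requires a compact open subgroup to be topologically finitely generated. It was used for certain Kac--Moody groups in \cite{CER} and \cite{CapRe}, and in general it rests on the theorems of Nikolov--Segal (\cite{NS}; see \cite[Proposition~II.12]{CM} and \cite[\S 1.8]{CRW17}). The second requires a large supply of contraction groups, which lie in every dense normal subgroup by a theorem of Caprace--Reid--Willis (\cite[Theorem~1.1]{CRW14}). This is how T.~Marquis proved the abstract simplicity of complete Kac--Moody groups over finite fields (\cite{Marquis}). For an arbitrary group in $\SSS$, neither approach shows that the dense normal subgroups have a nontrivial intersection.

Our main result describes the abstract normal subgroups of all groups in $\SSS$.

\begin{thmintro}\label{thmintro monolith}
Let $G\in\SSS$, and let $M$ be the intersection of all nontrivial normal subgroups of $G$.
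\begin{enumerate}
\item
The group $M$ is dense in $G$ and abstractly simple. Every nontrivial subgroup of $G$ normalised by $M$ contains $M$.
\item
The group $M$ contains an infinite compact subgroup $K$ which has an open normaliser and is commensurated by $G$. For the group topology in which $K$ is open, $M$ belongs to $\SSS$.
\item
The group $G$ is abstractly simple if and only if $K$ is open in $G$.
\end{enumerate}
\end{thmintro}

In \cite[\S 1.3]{CRW17}, the abstract simplicity of a group $G\in\SSS$ is shown to be equivalent to the conjunction of two properties:
\begin{itemize}
\item[(S1)] every nontrivial normal subgroup of $G$ contains an infinite compact commensurated subgroup with open normaliser;
\item[(S2)] every infinite compact commensurated subgroup of $G$ is open.
\end{itemize}
Property (S1) is proved there when a compact open subgroup is finitely generated, and when the centraliser lattice is nontrivial. It is left open for three of the five types into which $\SSS$ is divided (see \cite[Table~1]{CRW17}). By Theorem~\ref{thmintro monolith}, it always holds. Recall that $G$ is {\bf locally hereditarily just-infinite} if every nontrivial closed subgroup with open normaliser is open.

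\begin{corintro}\label{corintro S2}
A group in $\SSS$ is abstractly simple if and only if it satisfies \textup{(S2)}. Every locally hereditarily just-infinite group in $\SSS$ is abstractly simple.
\end{corintro}

For compactly presented groups, any gap between $M$ and $G$ is detected by a central extension. In the following statement, $\QQ$ carries the discrete topology, and extensions are extensions of topological groups.

\begin{thmintro}\label{thmintro presented}
Let $G\in\SSS$ be compactly presented. Then $M=[G,G]$, and the abelian group $G/M$ is divisible. If every central extension of $G$ by $\QQ$ splits, then $G$ is abstractly simple.
\end{thmintro}

The last hypothesis can be read off a geometric action.

\begin{thmintro}\label{thmintro complex}
Let $G$ be a topologically simple totally disconnected locally compact group. Assume that $G$ acts on a simply connected locally finite simplicial complex $X$, with compact open vertex stabilisers and finitely many orbits of vertices, and that $H^2(G\backslash X,\QQ)=0$. Then $G$ is abstractly simple.

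In particular, a topologically simple closed group of automorphisms is abstractly simple in each of the following cases:
\begin{enumerate}
\item
it acts cocompactly on a locally finite tree;
\item
it acts chamber-transitively, preserving types, on a locally finite building of finite rank.
\end{enumerate}
\end{thmintro}

The classical simplicity theorems in this setting rely on an independence property (\cite{Tits70}, \cite{HP}) or on an algebraic structure. Theorem~\ref{thmintro complex} needs neither. Together with the result of Caprace--Monod quoted above, it gives a simplicity theorem for all locally compact groups with a BN-pair.

\begin{corintro}\label{corintro BN}
Let $G$ be a topological group with a BN-pair of finite rank and of irreducible non-spherical type, such that $B$ is compact and open. Set $Z=\bigcap_{g\in G}gBg\inv$. Then $G$ has a closed cocompact normal subgroup $H$ containing $Z$ such that $H/Z$ is abstractly simple.
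\end{corintro}

The R\'emy--Ronan completion of a Kac--Moody group of indecomposable indefinite type over a finite field is topologically simple (\cite[Theorem~2.A.1]{Remy}, \cite[Proposition~11]{CaRe}). The main theorem of \cite{Marquis} is therefore a special case of Theorem~\ref{thmintro complex}~(2).

Our method also applies to complete Kac--Moody groups that are not locally compact. Let $\G_A^{pma}(k)$ denote the Mathieu--Rousseau completion of the simply connected Kac--Moody group with generalised Cartan matrix $A$ over a field $k$, and let $Z'$ be the kernel of its action on its building.

\begin{thmintro}\label{thmintro KM}
Let $A$ be indecomposable of indefinite type, and let $k$ be any field. Then every proper normal subgroup of $\G_A^{pma}(k)$ is contained in $Z'$. In particular, $\G_A^{pma}(k)/Z'$ is abstractly simple.
\end{thmintro}

The simplicity of this quotient was known in characteristic zero (R.~Moody, \cite{Moody}), over fields of characteristic $p$ that are not algebraic over $\FF_p$ (G.~Rousseau, \cite[Th\'eor\`eme~6.19]{Rousseau}), and over finite fields (\cite{Marquis}). Theorem~\ref{thmintro KM} settles the remaining case of infinite algebraic extensions of $\FF_p$ (see \cite[\S 6]{Mini}), with one proof for all fields.

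\begin{remarkintro}
We do not claim that $M=G$ for every $G\in\SSS$. Theorem~\ref{thmintro monolith} reduces this equality to a condition on compact subgroups, and Theorems~\ref{thmintro presented} and \ref{thmintro complex} verify that condition under their respective hypotheses. Over infinite fields, we only consider the Mathieu--Rousseau completion.
\end{remarkintro}

\medskip

The results on the class $\SSS$ all come from the following statement, which is of independent interest. We write $[x,y]=xyx\inv y\inv$.

\begin{thmintro}\label{thmintro commutators}
Let $G\in\SSS$, let $U$ be a compact open subgroup of $G$, and let $\Sigma$ be a compact symmetric generating set of $G$ with $U\subseteq\Sigma=U\Sigma U$. Then $U$ has an infinite closed normal subgroup $K$, commensurated by $G$, with the following property. For any $f_1,\dots,f_r\in G$ such that $\Sigma=f_1U\cup\dots\cup f_rU$, every element of $K$ can be written as
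$$[f_1,k_1][f_2,k_2]\cdots[f_r,k_r]\qquad\textrm{with $k_1,\dots,k_r\in K$.}$$
\end{thmintro}

The group $K$ does not depend on the $f_i$, and these can be chosen inside any given dense normal subgroup. Hence all dense normal subgroups contain $K$.

The proof is by successive approximation, as in the classical proof that the derived subgroup of a finitely generated pro-$p$ group is closed (see \cite[Chapter~1]{DDMS}). The difference is that the $f_i$ are not taken in a compact group, and it is their failure to normalise $U$ that produces the corrections. Let $Y$ be a small open subgroup of $K$ which is normal in $U$. If $k_i$ is multiplied by an element $y\in Y$, then modulo $Y$ the commutator $[f_i,k_i]$ changes by a conjugate of $f_iyf_i\inv$. Errors lying in the larger group generated by the $f_iYf_i\inv\cap K$ can thus be corrected modulo $Y$, without adding any factor to the product. We choose $K$ so that repeating this enlargement always leads from $Y$ to $K$. No contraction groups, local finite generation or results on finite simple groups are needed.

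\medskip

Section~\ref{section prelim} collects notation and known facts. In Section~\ref{section stable} we construct $K$, and in Section~\ref{section commutators} we prove Theorem~\ref{thmintro commutators} and its analogue for Kac--Moody groups. Theorems~\ref{thmintro monolith} and \ref{thmintro KM} are deduced in Section~\ref{section consequences}. The proofs of Theorems~\ref{thmintro presented} and \ref{thmintro complex} occupy Section~\ref{section final}.

\section{Preliminaries}\label{section prelim}
\subsection{Notations}
Topological groups are Hausdorff, and subgroups are not assumed to be closed. We abbreviate ``totally disconnected locally compact'' to t.d.l.c. A subgroup $K$ of a group $G$ is {\bf commensurated} by $G$ if $K\cap gKg\inv$ has finite index in both $K$ and $gKg\inv$ for all $g\in G$. If $K$ is compact, this means that the intersection is open in both groups.

We will use the following standard fact. Let $K$ be a profinite subgroup of an abstract group $H$, and assume that conjugation by any element of $H$ restricts to a topological isomorphism between two open subgroups of $K$. Then $H$ has a unique group topology for which $K$ is a compact open subgroup with its given topology.

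A group $G\in\SSS$ is not compact, because a topologically simple profinite group is finite. Hence it has no nontrivial compact normal subgroup. Since its compact open subgroups are nontrivial, it is not abelian. The next lemma is due to Barnea--Ershov--Weigel (\cite[Theorem~4.8]{BEW}); we recall the short proof.

\begin{lemma}\label{lemma QZ}
Let $G\in\SSS$. Then no nontrivial element of $G$ has an open centraliser. In particular, no nontrivial finite subgroup of $G$ has an open normaliser.
\end{lemma}
\begin{proof}
The elements with open centraliser form a normal subgroup. If it is nontrivial, it is dense, and hence contains a finite set $F$ which generates $G$ together with a compact open subgroup $U$. Some open normal subgroup of $U$ is centralised by $F$. It is then a nontrivial compact normal subgroup of $G$, which is impossible.
\end{proof}

\subsection{Compactly presented groups}
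A locally compact group is {\bf compactly presented} if for some, or equivalently any, compact generating set it is defined by relations of bounded length. A group acting properly and cocompactly on a simply connected locally finite simplicial complex is compactly presented (see \cite[\S 8.A]{CH} for both statements).

\begin{lemma}\label{lemma finite normal generation}
Let $\widetilde{G}$ be a compactly generated locally compact group and let $D$ be a discrete normal subgroup. If $\widetilde{G}/D$ is compactly presented, then $D$ is generated by finitely many conjugacy classes of $\widetilde{G}$.
\end{lemma}
\begin{proof}
Let $\Omega$ be a compact symmetric generating set of $\widetilde{G}$ containing $1$. Choose $\ell\geq 2$ such that $\widetilde{G}/D$ is defined by the relations of length at most $\ell$ among the images of the elements of $\Omega$. Then $D$ is the normal closure of the finite set $D\cap\Omega^{\ell}$.
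\end{proof}

\subsection{Buildings and BN-pairs}\label{subsection buildings}
Let $G$ be a group with a BN-pair of irreducible type. By Tits' transitivity lemma (\cite[Lemma~6.61]{AB}), a normal subgroup $N$ of $G$ either is contained in $\bigcap_{g\in G}gBg\inv$ or satisfies $G=NB$.

The Davis realisation of a locally finite building of finite rank is a contractible locally finite simplicial complex (\cite{Davis}). Its quotient by a chamber-transitive group of type-preserving automorphisms is the Davis chamber, which is a finite cone.

\subsection{The Mathieu--Rousseau completion}\label{subsection MR}
Let $A=(a_{ij})_{1\leq i,j\leq n}$ be a generalised Cartan matrix, with simple roots $\alpha_1,\dots,\alpha_n$ and set of positive roots $\Delta_+$. The simple reflections are given by $s_i(\alpha_j)=\alpha_j-a_{ij}\alpha_i$. Let $k$ be a field, let $T$ be the standard torus of $\G_A^{pma}(k)$, and let $\overline{s}_i\in\G_A^{pma}(k)$ be a lift of $s_i$. For $\alpha\in\Delta_+$ and $h\geq 1$, we write $U_{(\alpha)}=\U^{ma}_{(\alpha)}(k)$ for the real or imaginary root group attached to $\alpha$, and $U_h=\U^{ma}_h(k)$ for the subgroup attached to the set of roots of height at least $h$. Thus $U^+:=U_1$ is the group $\U^{ma+}(k)$. We only need the following properties, for which we refer to \cite[\S 3 and 6.3]{Rousseau} and \cite[\S 2.2]{Marquis}.
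\begin{itemize}
\item[(KM1)]
The group $\G_A^{pma}(k)$ has a BN-pair with Borel subgroup $B=T\ltimes U^+$ and simple reflections $s_1,\dots,s_n$, and $Z'$ is the intersection of the conjugates of $B$. Being of simply connected type, $\G_A^{pma}(k)$ is generated by the conjugates of $U^+$.
\item[(KM2)]
The groups $U_h$ are normal in $B$ and satisfy $[U^+,U_h]\subseteq U_{h+1}$. They form a basis of identity neighbourhoods for a Hausdorff group topology on $\G_A^{pma}(k)$, for which $U^+$ is complete.
\item[(KM3)]
The root groups $U_{(\alpha)}$ with $\height(\alpha)=h$ are contained in $U_h$ and normalised by $T$. Their images generate $U_h/U_{h+1}$.
\item[(KM4)]
If $\alpha$ and $s_i\alpha$ are both positive roots, then $\overline{s}_iU_{(\alpha)}\overline{s}_i^{\thinspace -1}=U_{(s_i\alpha)}$.
\end{itemize}

\begin{lemma}\label{lemma raising}
Assume that $A$ is indecomposable of indefinite type. Then for each $\alpha\in\Delta_+$ there is an index $i$ such that $s_i\alpha\in\Delta_+$ and $\height(s_i\alpha)>\height(\alpha)$.
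\end{lemma}
\begin{proof}
Write $\alpha=\sum_j v_j\alpha_j$, where the vector $v$ is nonzero and has nonnegative entries. By \cite[Theorem~4.3]{Kac}, some entry $(Av)_i$ is negative. We have $s_i\alpha=\alpha-(Av)_i\alpha_i$.
\end{proof}

\section{Stable subgroups}\label{section stable}
In this section, $G$ is a t.d.l.c.\ group, $U$ is a compact open subgroup, and $\Sigma$ is a compact symmetric subset of $G$ with $U\subseteq\Sigma=U\Sigma U$. In particular, $\Sigma$ is a finite union of left cosets of $U$. We set
$$V:=\bigcap_{s\in\Sigma}sUs\inv,$$
which is an open normal subgroup of $U$. For a closed normal subgroup $Y$ of $U$ contained in $V$, we define
$$Y^+:=\la V\cap sYs\inv \ | \ s\in\Sigma\ra.$$
We call $Y$ {\bf stable} if $Y^+=Y$. For instance, $V$ is stable.

\begin{lemma}\label{lemma plus}
Let $Y$ be a closed normal subgroup of $U$ contained in $V$.
\begin{enumerate}
\item
For each $s\in\Sigma$, the group $V\cap sYs\inv$ is normal in $V$.
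\item
If $\Sigma=f_1U\cup\dots\cup f_rU$, then $Y^+=(V\cap f_1Yf_1\inv)\cdots(V\cap f_rYf_r\inv)$.
\item
The group $Y^+$ is a closed normal subgroup of $U$, and $Y\leq Y^+\leq V$.
\item
If $Y$ is open in a stable subgroup $L$, then the sequence defined by $Y_0=Y$ and $Y_{j+1}=Y_j^+$ is eventually equal to a stable open subgroup of $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $sYs\inv$ is normal in $sUs\inv$, which contains $V$. This proves (1). As $sYs\inv$ only depends on the coset $sU$, statement (2) follows, and it shows that $Y^+$ is compact. Conjugation by $U$ permutes the groups $V\cap sYs\inv$, because $U\Sigma=\Sigma$, and $Y$ is one of them. This gives (3). In (4), the sequence $(Y_j)$ is increasing by (3) and contained in $L$ by stability. It becomes constant since $Y$ has finite index in $L$.
\end{proof}

The compactness argument in the next proof goes back to \cite[Lemma~1.4.1]{BM} and \cite[Proposition~2.5]{CM}.

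\begin{lemma}\label{lemma minimal}
Assume that $G\in\SSS$ and that $\Sigma$ generates $G$. Then there is a minimal nontrivial stable subgroup $K$. It is infinite, it is commensurated by $G$, and it has no proper stable open subgroup.
\end{lemma}
\begin{proof}
Consider the open subgroup $V':=\bigcap_{s\in\Sigma}s\inv Vs$ of $V$. If a stable subgroup $Y$ is contained in $V'$, then $sYs\inv=V\cap sYs\inv\leq Y$ for all $s\in\Sigma$. In that case $Y$ is a compact normal subgroup of $G$, and hence is trivial. Every nontrivial stable subgroup therefore meets the compact set $V\setminus V'$. It follows that the intersection of a chain of nontrivial stable subgroups is nontrivial, and it is clearly stable. Since $V$ is nontrivial and stable, Zorn's lemma provides $K$.

The group $K$ is infinite by Lemma~\ref{lemma QZ}. Its open subgroups are thus nontrivial, so that by minimality no proper one is stable. Finally, for $s\in\Sigma$ the group $K\cap sKs\inv$ contains $V\cap sKs\inv$, and so it is open in $sKs\inv$. Since $\Sigma$ is symmetric and generates $G$, this shows that $G$ commensurates $K$.
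\end{proof}

\section{Products of commutators}\label{section commutators}
We begin with the correction step, which is purely algebraic. Let $V$ be a subgroup of a group $G$, and let $f_1,\dots,f_r\in G$. Set $V_i:=V\cap f_i\inv Vf_i$ and consider the map
$$w\co V_1\times\dots\times V_r\to V: (k_1,\dots,k_r)\mapsto [f_1,k_1]\cdots[f_r,k_r].$$

\begin{lemma}\label{lemma correction}
Let $Y$ be a normal subgroup of $V$. For each $i$, let $Z_i$ be a subgroup of $V\cap f_iYf_i\inv$ such that $Z_iY$ is normal in $V$. Then for all $k_i\in V_i$ and all $z\in Z_1\cdots Z_rY$, there exist $y_i\in Y\cap V_i$ such that
$$w(k_1y_1,\dots,k_ry_r)\equiv w(k_1,\dots,k_r)\, z \pmod{Y}.$$
\end{lemma}
\begin{proof}
Set $a_i:=f_ik_if_i\inv\in V$ and $b_i:=k_i\inv\in V$, so that $[f_i,k_i]=a_ib_i$. Given $z_i\in Z_i$, the element $y_i:=f_i\inv z_if_i$ belongs to $Y\cap V_i$, and
$$[f_i,k_iy_i]=a_i\,z_i\,y_i\inv\, b_i\equiv a_iz_ib_i\pmod{Y}.$$
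With $c_i:=b_i(a_{i+1}b_{i+1})\cdots(a_rb_r)\in V$, we obtain
$$w(k_1y_1,\dots,k_ry_r)\equiv w(k_1,\dots,k_r)\,(c_1\inv z_1c_1)\cdots(c_r\inv z_rc_r)\pmod{Y}.$$
The elements $c_i$ do not depend on $z_1,\dots,z_r$, and conjugation by $c_i$ permutes $Z_iY/Y$. Hence, as the $z_i$ vary, the product of the $c_i\inv z_ic_i$ takes all values in $Z_1\cdots Z_rY/Y$.
\end{proof}

\begin{theorem}\label{thm commutators}
Let $G$, $U$, $\Sigma$ and $V$ be as in Section~\ref{section stable}, and write $\Sigma=f_1U\cup\dots\cup f_rU$. Let $L$ be a stable subgroup, and let $L^{\flat}$ be the intersection of all stable subgroups that are open in $L$. Then every element of $L^{\flat}$ is of the form $[f_1,k_1]\cdots[f_r,k_r]$ with $k_1,\dots,k_r\in L$.
\end{theorem}
\begin{proof}
Consider the compact set
$$P:=w\big((L\cap V_1)\times\dots\times(L\cap V_r)\big)\subseteq V,$$
which contains $1$. Let $Y$ be an open subgroup of $L$ which is normal in $U$. By Lemma~\ref{lemma plus}~(1) and (2), we may apply Lemma~\ref{lemma correction} to $Y$ and the groups $Z_i=V\cap f_iYf_i\inv$, whose product is $Y^+$. Since the corrections $y_i$ lie in $Y\cap V_i\subseteq L\cap V_i$, we get
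$$PY^+\subseteq PY.$$
The same inclusion holds for each term of the sequence $Y_0=Y$, $Y_{j+1}=Y_j^+$, since all these groups are open in $L$ and normal in $U$. By Lemma~\ref{lemma plus}~(4), some $Y_m$ is stable. Therefore
$$L^{\flat}\subseteq Y_m\subseteq PY_m\subseteq PY_{m-1}\subseteq\dots\subseteq PY.$$
The groups $Y$ under consideration form a basis of identity neighbourhoods in $L$, and $P$ is compact. Hence the intersection of the sets $PY$ is $P$, and $L^{\flat}\subseteq P$.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmintro commutators}}
Let $K$ be given by Lemma~\ref{lemma minimal}. Then $K^{\flat}=K$, and we apply Theorem~\ref{thm commutators} with $L=K$.\hspace{\fill}$\Box$

\medskip

For Kac--Moody groups, completeness replaces compactness, and one element for each simple reflection is enough. We use the notation of Section~\ref{subsection MR}.

\begin{theorem}\label{thm commutators KM}
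Let $A$ be indecomposable of indefinite type and let $k$ be any field. For $i=1,\dots,n$, let $f_i$ be an arbitrary element of $B\overline{s}_iB$. Then every element of $U^+$ is of the form $[f_1,k_1]\cdots[f_n,k_n]$ with $k_1,\dots,k_n\in U^+$.
\end{theorem}
\begin{proof}
We take $V=U^+$ in the definition of $V_i$ and $w$. Fix $h\geq 1$ and set $Z_i:=U_h\cap f_iU_{h+1}f_i\inv$. By (KM2), the group $U_h/U_{h+1}$ is central in $U^+/U_{h+1}$, so that $Z_iU_{h+1}$ is normal in $U^+$. We claim that
\begin{equation}\label{eq layer}
Z_1\cdots Z_nU_{h+1}=U_h.
\end{equation}
Let $\alpha\in\Delta_+$ have height $h$, and let $i$ be as in Lemma~\ref{lemma raising}. By (KM3) and (KM4),
$$U_{(\alpha)}=\overline{s}_iU_{(s_i\alpha)}\overline{s}_i^{\thinspace -1}\leq \overline{s}_iU_{h+1}\overline{s}_i^{\thinspace -1}.$$
Write $f_i=b\overline{s}_ib'$ with $b,b'\in B$. As $B$ normalises $U_h$ and $U_{h+1}$, we deduce that $bU_{(\alpha)}b\inv\leq Z_i$. Now $bU_{(\alpha)}b\inv$ and $U_{(\alpha)}$ have the same image in $U_h/U_{h+1}$, because $T$ normalises $U_{(\alpha)}$ and $U^+$ centralises this quotient. Thus (\ref{eq layer}) follows from (KM3).

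Let $u\in U^+$. We construct elements $k_i^{(h)}\in V_i$ such that $w(k_1^{(h)},\dots,k_n^{(h)})\equiv u$ modulo $U_h$, starting from $k_i^{(1)}=1$. Given these elements for some $h$, Lemma~\ref{lemma correction} with $Y=U_{h+1}$, together with (\ref{eq layer}), yields suitable elements $k_i^{(h+1)}\in k_i^{(h)}U_{h+1}$. By (KM2), the sequence $(k_i^{(h)})_{h\geq 1}$ converges to some $k_i\in U^+$, and $[f_1,k_1]\cdots[f_n,k_n]=u$ by continuity.
\end{proof}

\section{Consequences of the commutator theorems}\label{section consequences}
Let $G\in\SSS$. We fix a compact open subgroup $U$, and we set $\Sigma:=U(\Omega\cup\Omega\inv\cup\{1\})U$ for some compact generating set $\Omega$ of $G$. Let $K$ be given by Theorem~\ref{thmintro commutators}. In this section and the next, $M$ denotes the subgroup generated by the conjugates of $K$ in $G$. The next proposition shows that this agrees with the notation of Theorem~\ref{thmintro monolith}. Since $M$ is a nontrivial normal subgroup, it is dense, and hence $G=MU$.

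\begin{prop}\label{prop monolith}
Every nontrivial subgroup of $G$ normalised by $M$ contains $M$.
\end{prop}
\begin{proof}
Let $N$ be such a subgroup. The normaliser of its closure is closed and contains $M$, so it is equal to $G$. Hence $N$ is dense, and we may choose $f_1,\dots,f_r\in N$ with $\Sigma=f_1U\cup\dots\cup f_rU$. As $K$ normalises $N$, the commutators $[f_i,k]$ with $k\in K$ all belong to $N$. Thus $K\leq N$ by Theorem~\ref{thmintro commutators}. Since $G=MU$ and $U$ normalises $K$, each conjugate of $K$ is a conjugate by an element of $M$. Therefore $M\leq N$.
\end{proof}

\begin{lemma}\label{lemma local action}
For each $m\in M$, there is an open subgroup $O$ of $U$ such that $[m,u]\in K$ for all $u\in O$.
\end{lemma}
\begin{proof}
Let $g\in G$. Since $K\cap gKg\inv$ is open in $gKg\inv$, any element of $gKg\inv$ which is close enough to $1$ lies in $K$.

If $m\in gKg\inv$ and $u\in gUg\inv$, then $[m,u]\in gKg\inv$, and $[m,u]$ tends to $1$ with $u$. So the statement holds for the elements of the conjugates of $K$. Assume that it holds for $m$ and $m'$. In the identity
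$$[mm',u]=(m[m',u]m\inv)\,[m,u],$$
for $u$ close to $1$, the first factor is an element of $mKm\inv$ close to $1$, and hence both factors lie in $K$. So the statement holds for $mm'$.
\end{proof}

\begin{lemma}\label{lemma generation}
The group $M$ is generated by $K$ and a finite set.
\end{lemma}
\begin{proof}
Choose a finite subset $F$ of $M$ with $\Sigma=FU$. Let $M_0\leq M$ be generated by $K$ and the $U$-conjugates of the elements of $F$. Then $M_0$ is normalised by $U$ and by $F$, and hence by $G$. As it contains $K$, we have $M_0=M$.

Let $f\in F$. By Lemma~\ref{lemma local action}, we have $ufu\inv=f[f\inv,u]\in fK$ for all $u$ in an open subgroup of $U$. Since $U$ normalises $K$, the $U$-conjugates of $f$ lie in finitely many left cosets of $K$. The lemma follows.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmintro monolith}}
By Proposition~\ref{prop monolith}, the group $M$ is contained in every nontrivial normal subgroup of $G$, and so it is their intersection. The same proposition, applied to the normal subgroups of $M$, shows that $M$ is abstractly simple. This proves (1).

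The group $K$ is infinite, compact, normalised by $U$ and commensurated by $G$. There is thus a non-discrete t.d.l.c.\ group topology on $M$ in which $K$ is a compact open subgroup. For this topology, $M$ is compactly generated by Lemma~\ref{lemma generation}, whence (2).

If $K$ is open in $G$, then the dense subgroup $M$ is open, and so $M=G$. Conversely, $K$ has countable index in $M$ by (2). If $M=G$, then $K$ is open in $G$ by Baire's theorem. This proves (3).\hspace{\fill}$\Box$

\subsection*{Proof of Corollary~\ref{corintro S2}}
If $G$ satisfies (S2), or is locally hereditarily just-infinite, then $K$ is open, and Theorem~\ref{thmintro monolith}~(3) applies. That abstract simplicity implies (S2) is known (see \cite[\S 1.3]{CRW17}).\hspace{\fill}$\Box$

\begin{remark}
The Tits core of $G$ is the subgroup generated by the closures of the contraction groups of its elements. It is contained in $M$ by \cite[Theorem~1.1]{CRW14}, and so it coincides with $M$ whenever it is nontrivial.
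\end{remark}

\subsection*{Proof of Theorem~\ref{thmintro KM}}
Let $N$ be a normal subgroup of $\G_A^{pma}(k)$ which is not contained in $Z'$. By Tits' transitivity lemma, $\G_A^{pma}(k)=NB$, and so $N$ contains an element $f_i\in\overline{s}_iB$ for each $i$. Then $U^+\leq N$ by Theorem~\ref{thm commutators KM}, and $N=\G_A^{pma}(k)$ by (KM1).\hspace{\fill}$\Box$

\section{Proof of Theorems~\ref{thmintro presented} and \ref{thmintro complex}}\label{section final}
We keep the notation $G$, $U$, $K$ and $M$ of Section~\ref{section consequences}. We first construct a covering group of $G$ in which $M$ becomes closed. It is a quotient of a semi-direct product; such products are a familiar tool in the study of dense normal subgroups (see \cite[Appendix~II]{CM} and \cite{RW}).

\begin{prop}\label{prop cover}
There exist a compactly generated t.d.l.c.\ group $\widetilde{G}$ containing $U$ as an open subgroup, and continuous surjective homomorphisms $\pi\co\widetilde{G}\to G$ and $\chi\co\widetilde{G}\to U/K$, with the following properties.
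\begin{enumerate}
\item
On $U$, the map $\pi$ is the identity and $\chi$ is the quotient map. In particular, $D:=\ker\pi$ is discrete.
\item
The group $\widetilde{M}:=\ker\chi$ is mapped isomorphically onto $M$ by $\pi$, and it centralises $D$. Moreover, $\widetilde{G}=\widetilde{M}U$.
\item
The group $\chi(D)$ is dense in $U/K$.
\end{enumerate}
\end{prop}
\begin{proof}
Form the abstract semi-direct product $M\rtimes U$, where $U$ acts by conjugation. The multiplication map $(m,u)\mapsto mu$ is a homomorphism onto $G$. Its kernel
$$\Gamma:=\{(u\inv,u) \ | \ u\in M\cap U\}$$
commutes with $M\times\{1\}$. The subgroup $\Gamma_K:=\{(x\inv,x) \ | \ x\in K\}$ of $\Gamma$ is normalised by $U$, and hence is normal in $M\rtimes U$. We set $\widetilde{G}:=(M\rtimes U)/\Gamma_K$. We let $\pi$ be induced by the multiplication map, and $\chi$ by the map $(m,u)\mapsto uK$.

Both $M$ and $U$ embed in $\widetilde{G}$, and the two resulting copies of $K$ coincide. The kernel of $\chi$ is thus the image $\widetilde{M}$ of $M$, while $D=\Gamma/\Gamma_K$. Moreover, $\chi(D)=(M\cap U)/K$, which is dense in $U/K$.

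It remains to define the topology. Let $m\in M$, and let $O$ be as in Lemma~\ref{lemma local action}. For $u\in O$, we have
$$(m,1)(1,u)(m,1)\inv=([m,u],u)\equiv(1,[m,u]u)=(1,mum\inv)\pmod{\Gamma_K}.$$
So conjugation by any element $g\in\widetilde{G}$ agrees with conjugation by $\pi(g)$ on an open subgroup of $U$. Hence $\widetilde{G}$ has a group topology in which $U$ is a compact open subgroup, and $\pi$ and $\chi$ are continuous for it. By Lemma~\ref{lemma generation}, the group $\widetilde{G}$ is generated by $U$ and a finite set.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmintro presented}}
We use the notation of Proposition~\ref{prop cover}. Since $D$ is discrete and normal, the centraliser of each element of $D$ is open. It contains $\widetilde{M}$, and so it has finite index in $\widetilde{G}=\widetilde{M}U$. The conjugacy classes of $\widetilde{G}$ contained in $D$ are therefore finite. As $G$ is compactly presented, Lemma~\ref{lemma finite normal generation} shows that $D$ is finitely generated. Consequently, the centraliser $C$ of $D$ in $\widetilde{G}$ is an open subgroup of finite index containing $\widetilde{M}$.

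The group $\pi(C)$ is open and contains $M$, and hence is equal to $G$. The group $Z:=C\cap D$ is central in $C$, and it is finitely generated because it has finite index in $D$. The open subgroup $R:=\chi(C)$ of $U/K$ commutes with the dense subgroup $\chi(D)$, so it is abelian. Since $C$ contains $\ker\chi$, the group $\chi(Z)$ is equal to $R\cap\chi(D)$, and so it is dense in $R$. We have
$$G/M\cong C/\widetilde{M}Z\cong R/\chi(Z).$$
In particular $[G,G]\leq M$, and equality holds because $[G,G]$ is a nontrivial normal subgroup. For $j\geq 1$, the subgroup $R^j$ of $j$-th powers is closed in $R$. The image of $\chi(Z)$ in $R/R^j$ is finite and dense, so that $R=\chi(Z)R^j$. Thus $G/M$ is divisible.

Assume now that $M\neq G$. Then $\chi(Z)$ is a proper dense subgroup of $R$, and hence is infinite. There is therefore a nonzero homomorphism $\lambda\co Z\to\QQ$. The group
$$E:=(C\times\QQ)/\{(z,-\lambda(z)) \ | \ z\in Z\}$$
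is a central extension of $C/Z\cong G$ by $\QQ$. If it split, there would be a continuous homomorphism $E\to\QQ$ restricting to the identity on $\QQ$, and hence a continuous homomorphism $C\to\QQ$ extending $\lambda$. But $C=\widetilde{M}(C\cap U)$, where $\widetilde{M}$ is perfect and $C\cap U$ is compact, so that every continuous homomorphism $C\to\QQ$ is zero. Hence $E$ does not split.\hspace{\fill}$\Box$

\medskip

The following lemma is a standard consequence of equivariant cohomology. We include a direct proof.

\begin{lemma}\label{lemma splitting}
Let $G$ be a t.d.l.c.\ group acting on a simply connected simplicial complex $X$ with compact open vertex stabilisers. If $H^2(G\backslash X,\QQ)=0$, then every central extension $E$ of $G$ by $\QQ$ splits.
\end{lemma}
\begin{proof}
Let $H$ be a compact open subgroup of $G$, with preimage $E_H$ in $E$. We claim that there is a unique continuous homomorphism $\rho_H\co E_H\to\QQ$ which is the identity on $\QQ$. It is unique because $H$ has no nonzero continuous homomorphism to $\QQ$. For the existence, choose a compact open subgroup $O$ of $E_H$. Then $O\cap\QQ=\{0\}$, and $\QQ\times O$ has some finite index $d$ in $E_H$. The transfer of the projection $\QQ\times O\to\QQ$ is a homomorphism $E_H\to\QQ$ which vanishes on an open subgroup and is multiplication by $d$ on the central subgroup $\QQ$. Dividing it by $d$ gives $\rho_H$. By uniqueness, the maps $\rho_H$ are compatible with inclusions and with conjugation.

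After barycentric subdivision, we may assume that an element of $G$ stabilising a simplex of $X$ fixes it pointwise. The cohomology of $G\backslash X$ is then that of the complex of $G$-invariant simplicial cochains on $X$. For a vertex $v$, we write $E_v$ and $\rho_v$ for the group and the homomorphism attached to its stabiliser.

Let $\mathcal{L}$ be the disjoint union of the $E$-sets $E/\ker\rho_v$, where $v$ runs through representatives for the orbits of vertices. It maps equivariantly onto the vertex set of $X$. The fibre $\mathcal{L}_v$ over any vertex $v$ is a $\QQ$-torsor, on which $E_v$ acts by translations through $\rho_v$. If $v$ and $v'$ are adjacent, then $\rho_v$ and $\rho_{v'}$ agree on $E_v\cap E_{v'}$. We may therefore choose, in an $E$-equivariant way, isomorphisms of torsors $t_{vv'}\co\mathcal{L}_v\to\mathcal{L}_{v'}$ for all oriented edges, with $t_{v'v}=t_{vv'}\inv$.

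The composite of these isomorphisms around an oriented triangle is a translation by a rational number, and this defines a $G$-invariant $2$-cocycle on $X$. By hypothesis, it is the coboundary of a $G$-invariant $1$-cochain. Subtracting this cochain from the $t_{vv'}$, we may assume that the composite around every triangle is the identity. Since $X$ is simply connected, the families $(\ell_v)$ with $\ell_v\in\mathcal{L}_v$ and $t_{vv'}(\ell_v)=\ell_{v'}$ for all edges then form a $\QQ$-torsor. The group $E$ acts on it, commuting with $\QQ$, and hence through a homomorphism $\rho\co E\to\QQ$. This homomorphism extends each $\rho_v$. It is thus continuous and is the identity on $\QQ$, so that $E$ splits.
\end{proof}

\subsection*{Proof of Theorem~\ref{thmintro complex}}
If $G$ is discrete, there is nothing to prove. Otherwise, the action on $X$ shows that $G$ is compactly presented, and in particular $G\in\SSS$. The first statement then follows from Lemma~\ref{lemma splitting} and Theorem~\ref{thmintro presented}.

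In case (1), we take for $X$ the tree, whose quotient is a graph. In case (2), we take for $X$ the Davis realisation of the building, whose quotient is contractible (see Section~\ref{subsection buildings}). In both cases, the vertex stabilisers are compact and open because the group is closed and $X$ is locally finite.\hspace{\fill}$\Box$

\subsection*{Proof of Corollary~\ref{corintro BN}}
The building of the BN-pair is locally finite, and $G/Z$ is a closed non-compact group of type-preserving automorphisms of it. By \cite[Corollary~3.1]{CM}, there is a closed cocompact normal subgroup $H$ of $G$ containing $Z$ such that $H/Z$ is topologically simple. As $G/Z$ is not compact, $H\neq Z$, and so $H$ is chamber-transitive by Tits' transitivity lemma. Theorem~\ref{thmintro complex}~(2) now shows that $H/Z$ is abstractly simple.\hspace{\fill}$\Box$

\end{document}
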